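\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\pl}{\partial}\newcommand{\x}{\xi}\newcommand{\ph}{\varphi}
\newcommand{\ep}{\varepsilon}\newcommand{\dl}{\delta}\newcommand{\iy}{\infty}
\newcommand{\tl}{\tilde}\newcommand{\Ai}{\operatorname{Ai}}
\newcommand{\Tr}{\operatorname{Tr}}\newcommand{\E}{\mathrm{E}}
\newcommand{\cP}{\mathcal P}\newcommand{\cE}{\mathcal E}
\newcommand{\head}[1]{\begin{center}{\bf #1}\end{center}}
\newcommand{\step}[1]{\medskip\noindent{\bf #1}}
\begin{document}

\head{\large Closed Differential Equations for the Airy Process\\ and the KPZ Fixed Point}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\head{Abstract}
The Airy process is the KPZ fixed point started from a narrow wedge. We show that for every initial profile, and every $m$, the $m$-point distribution function of the KPZ fixed point satisfies explicit scalar evolution equations that contain no other unknown. It is their only analytic solution with the natural boundary behavior where two points merge, so the equations determine all these distributions from the one-point distribution. For finitely many narrow wedges we also obtain a system of ordinary differential equations, with boundary conditions that single out the relevant solution.

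\head{I. Introduction}

The Airy process of Pr\"ahofer and Spohn \cite{PS} describes the fluctuations of an interface grown from a single point. The KPZ fixed point $h(t,\tau)$ of Matetski, Quastel and Remenik \cite{MQR} does the same for an arbitrary initial profile $h_0$. When $h_0$ is a narrow wedge, equal to $0$ at the origin and $-\iy$ elsewhere, $h(1,\tau)+\tau^2$ is the Airy process. Differential equations for its finite-dimensional distributions were asked for in \cite{J,PS}. Tracy and Widom \cite{TW} found a system of matrix ordinary differential equations. Adler and van Moerbeke \cite{AvM2}, for two points, and Wang \cite{W}, for any number, found a partial differential equation for the distribution function itself. Bertola and Cafasso \cite{BC} gave an isomonodromic description, and Baik, Prokhorov and Silva \cite{BPS} extended the system of \cite{TW} to several values of $t$. All of this concerns a single narrow wedge.

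For general $h_0$, Quastel and Remenik \cite{QR} proved that the one-point distribution is governed by the KP equation, and Quastel and Rodriguez \cite{QRo} recently proved that this equation characterizes it when $h_0$ is bounded above. Less is known for $m>1$ points. By \cite{QR} an auxiliary $m\times m$ matrix, whose trace is a logarithmic derivative of the distribution function, solves the matrix KP equation. Rodriguez \cite{Ro} showed that the distribution function solves KP with a forcing term built from this matrix. Neither equation is closed in the distribution function. Moreover, it is pointed out in \cite{QR} that the obvious initial data do not suffice to determine the matrix.

Here we give closed equations for every $h_0$ and every $m$, and prove that with suitable boundary conditions they determine the distributions. We also extend the system of \cite{TW} from one wedge to any finite number and prove a uniqueness theorem for it.

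\head{II. Statement}

Let $h_0:\mathbb R\to[-\iy,\iy)$ be upper semicontinuous and not identically $-\iy$, with $h_0(x)\le C_0(1+|x|)$. For $t>0$ and $\tau_1<\cdots<\tau_m$ set
\[F_m=\Pr\big(h(t,\tau_1)\le\x_1,\ldots,h(t,\tau_m)\le\x_m\big),\qquad
\pl_j=\frac{\pl}{\pl\x_j},\quad \nabla_j=\frac{\pl}{\pl\tau_j}.\]

\step{Theorem 1.} {\it $F_m$ is positive, smooth, and real analytic in the $\tau_j$ and $\x_j$. For $j=1,\ldots,m$ the function $\ph=\log F_m$ satisfies
\begin{multline}\label{main}
\pl_t\pl_j\ph+\tfrac1{12}\pl_j^4\ph+\tfrac12(\pl_j^2\ph)^2+\tfrac14\nabla_j^2\ph\\
+\sum_{i\ne j}\left\{\tfrac13\pl_i^3\pl_j\ph+(\pl_i^2\ph)(\pl_i\pl_j\ph)
+\frac{(\nabla_i\pl_j\ph)^2-(\pl_i^2\pl_j\ph)^2}{4\,\pl_i\pl_j\ph}\right\}=0,
\end{multline}
and for $i\ne j$ it satisfies
\begin{equation}\label{static}
\pl_j\,\frac{\nabla_i\pl_j\ph}{\pl_i\pl_j\ph}+\pl_i\,\frac{\nabla_j\pl_i\ph}{\pl_i\pl_j\ph}=0.
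\end{equation}
For each $t$ the zeros of the denominators are nowhere dense. The equations hold away from these zeros, and the quotients in (\ref{main}) extend smoothly across them.}

\medskip
When $m=1$ the sum is empty and (\ref{main}) is the KP equation of \cite{QR}. Equation (\ref{static}) has the form of an identity of Adler and van Moerbeke \cite{AvM1} for two-Toda tau functions.

The boundary conditions for $m\ge2$ are imposed where the last two points merge. Replace the variables $\tau_m,\x_m$ by $\ep>0$ and $z\in\mathbb R$, where
\[\tau_m=\tau_{m-1}+\ep^2,\qquad \x_m=\x_{m-1}+\ep z.\]
Let $\ph^+$ be $\log F_{m-1}$ with the $m$th point omitted, and $\ph^-$ the same with the $(m-1)$st point omitted. Put $c=\pl_{m-1}\ph^+$ and $g(z)=-\E\,(Z-z)_+$, where $Z$ is normal with mean $0$ and variance $2$. The conditions on $\ph$ are these.
\begin{itemize}
\item[(i)] $\ph$ is smooth in all variables for $\ep\ge0$, it is real analytic in $\ep$ on $[0,\iy)$, and $\ph=\ph^++\ep\,c\,g(z)+O(\ep^2)$.
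\item[(ii)] Each Taylor coefficient of $\ph-\ph^\pm$ at $\ep=0$ decreases faster than any power of $|z|$ as $z\to\pm\iy$.
\item[(iii)] Each Taylor coefficient of $\ph-\ph^+$ at $\ep=0$ tends to zero as $\x_{m-1}\to+\iy$.
\end{itemize}
The first-order term in (i) expresses the known fact that $h(t,\cdot)$ is locally Brownian \cite{H,MQR}. Condition (ii) says that of two nearby constraints only the lower one matters.

\step{Theorem 2.} {\it For every $h_0$ and every $m\ge2$, $\log F_m$ satisfies (i)--(iii). It is the only function that satisfies (i)--(iii) and solves (\ref{main}) for $j=m-1$ and $j=m$ wherever the denominators are nonzero.}

\medskip
By induction, the equations (\ref{main}) determine every $F_m$ from $F_1$. When $h_0$ is bounded above, the case $m=1$ determines $F_1$ from $h_0$ within the class of solutions specified in \cite{QRo}. For such $h_0$, therefore, (\ref{main}) characterizes the law of $h(t,\cdot)$. Our proofs do not use \cite{QRo}. We do not know whether analyticity in $\ep$ can be dropped from (i).

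For finitely many wedges there is a characterization that needs no analyticity. Take $t=1$, which loses nothing by scaling. Let $h_0(\sigma_k)=-\eta_k$ at points $\sigma_1<\cdots<\sigma_n$, and $h_0=-\iy$ elsewhere. Write $\tau,\x,\sigma,\eta$ for the diagonal matrices with these entries. The unknowns $q,\tl q,r,\tl r$ are matrix functions of $s$, of sizes $m\times n$, $n\times m$, $m\times m$ and $n\times n$. The system is
\begin{align}
q''+2(\tau q'-q'\sigma)&=(s+\x)\,q+q\,\eta+2q\tl qq-2[\tau,r]\,q-2q\,[\sigma,\tl r],\label{o1}\\
\tl q''+2(\sigma\tl q'-\tl q'\tau)&=\tl q\,(s+\x)+\eta\,\tl q+2\tl qq\tl q-2[\sigma,\tl r]\,\tl q-2\tl q\,[\tau,r],\label{o2}\\
r'=-q\tl q,&\qquad \tl r'=-\tl qq.\label{o3}
\end{align}
Let $B$ be Brownian motion with transition density $p_\dl(w)=(4\pi\dl)^{-1/2}e^{-w^2/4\dl}$. Let $P$ be the strictly upper triangular matrix whose $i,j$ entry, for $i<j$, is the density for $B$ to go from $\x_i$ at time $\tau_i$ to $\x_j$ at time $\tau_j$ with $B(\tau_l)\le\x_l$ for $i<l<j$. Define $\tl P$ likewise from $\sigma$ and $\eta$, and set $A_x(s)=e^{2x^3/3+xs}\Ai(s+x^2)$.

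\step{Theorem 3.} {\it The system (\ref{o1})--(\ref{o3}) has exactly one solution such that, as $s\to+\iy$,
\begin{equation}\label{bc}
\begin{gathered}
q_{jk}\sim A_{\sigma_k-\tau_j}(s+\x_j+\eta_k),\qquad \tl q_{kj}\sim A_{\tau_j-\sigma_k}(s+\x_j+\eta_k),\\
r\to-P,\qquad \tl r\to-\tl P.
\end{gathered}
\end{equation}
This solution exists for all real $s$, and
\[F_m=\exp\left\{-\int_0^\iy s\,\Tr\,q(s)\,\tl q(s)\,ds\right\}.\]}

The system is of the type that \cite{BPS} attaches to integrable operators with cubic exponentials. For $n=1$ it is the system of \cite{TW}, in the vector form given in \cite{BPS}. What is new is that it governs several wedges, and that (\ref{bc}) determines the solution. For $m=n=1$ and $\tau=\sigma$ that solution is the Hastings--McLeod function \cite{HM}.

\head{III. Proof}

We use the commutator method of \cite{TW} and the linear equations for the kernel observed in \cite{QR}. The resolvent identities that result belong to the multicomponent KP hierarchy \cite{KL}. A related passage from rotation coefficients to a scalar potential is made for the Darboux system in \cite{XFP}.

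\step{1. The kernel.} For any real $\gamma$ with $t\gamma+\Re x>0$ let
\[S_x(w)=\frac1{2\pi i}\int_{\Re\zeta=\gamma}e^{t\zeta^3/3+x\zeta^2+w\zeta}\,d\zeta.\]
Let $\theta_\pm=\inf\{s\ge0:B(s)\le h_0(\pm s)\}$ and
\[S^\pm_x(y,u)=\E\big[S_{x-\theta_\pm}(B(\theta_\pm)-u);\ \theta_\pm<\iy\ \big|\ B(0)=y\big],\]
and define
\begin{multline*}
W(x,u;x',v)=\int_{\mathbb R}\Big\{S^-_{-x}(y,u)\,S_{x'}(y-v)+S_{-x}(y-u)\,S^+_{x'}(y,v)\\
-S^-_{-x}(y,u)\,S^+_{x'}(y,v)\Big\}\,dy.
\end{multline*}
We take two facts from \cite{MQR}. The first is that $h(t,\cdot)$ is almost surely finite and continuous. The second, in the form recorded in \cite[\S1.1]{QR}, is that
\[F_m=\det(I-K\chi),\qquad K_{ij}(u,v)=W(\tau_i,u;\tau_j,v)-\mathbf 1_{i<j}\,p_{\tau_j-\tau_i}(u-v),\]
where $\chi={\rm diag}\,(\chi_j)$ and $\chi_j$ is the indicator function of $(\x_j,\iy)$.

Let $t$ lie in a compact subset of $(0,\iy)$ and $x,x'$ in a compact subset of $\mathbb C$. We claim that for each large $N$ and all complex $u,v$,
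\begin{equation}\label{bd}
|W(x,u;x',v)|\le C\,\omega(u)\,\omega(v),\qquad \omega(u)=e^{-N\Re u+(\Re u)_-^2+(\Im u)^2}.
\end{equation}
For $s\ge0$ take $\gamma=N+2s/t$ in the integral for $S_{x-s}(b-u)$. The modulus of the integrand is a Gaussian in $\Im\zeta$ with coefficient $t\gamma+\Re x-s\ge s+1$, and $t\gamma^3/3-s\gamma^2=-4s^3/3t^2+O(s^2+1)$. Hence
\[|S_{x-s}(b-u)|\le C\,e^{-s^3/t^2+Nb}\,\omega(u)\]
if $b\le C_0(1+s)$, and for all real $b$ if $s=0$. Now $B(\theta)\le C_0(1+\theta)$ for $\theta=\theta_\pm$. So $e^{-\theta^3/t^2+NB(\theta)}\le C\,e^{\kappa B(\theta)-\kappa^2\theta}$ both for $\kappa=N$ and for $\kappa=-N-1$. Optional stopping gives
\[|S^\pm_x(y,u)|\le C\,\omega(u)\,\min\big(e^{Ny},e^{-(N+1)y}\big),\]
and (\ref{bd}) follows.

Thus $W$ is entire in $x,u,x',v$ and smooth in $t$, and it inherits from $S$ the equations
\begin{equation}\label{lin}
\pl_xW=-\pl_u^2W,\qquad \pl_{x'}W=\pl_v^2W,\qquad \pl_tW=-\tfrac13(\pl_u^3+\pl_v^3)W.
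\end{equation}
The function $p_{x'-x}(u-v)$ satisfies the same equations.

The conjugated kernel $e^{iu}K_{ij}(u,v)e^{-jv}$, where $i$ and $j$ are the indices, is $O(e^{-(u+v)/2})$ with all its derivatives when $u$ and $v$ are bounded below. Operators will be understood after this conjugation, which justifies differentiating the Fredholm series and integrating by parts. If the half-lines are translated to $(0,\iy)$, the bound persists for $\tau_j,\x_j$ in a complex neighborhood. So $F_m$ is smooth, and analytic in these variables. If $F_m$ vanished at a point, it would vanish for all smaller $\x_j$ by monotonicity, and then for all $\x_j$ by analyticity. Therefore $F_m>0$ and $I-K\chi$ is invertible.

\step{2. The resolvent.} Let $R=K+K\chi(I-K\chi)^{-1}K$, a smooth kernel satisfying $R=K+K\chi R=K+R\chi K$. Put
\[Q^{kl}_{ij}=(\pl_u^k\pl_v^lR_{ij})(\x_i,\x_j),\qquad Q=Q^{00}.\]
Since $\pl_a\chi_a$ is minus the point mass at $\x_a$,
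\begin{equation}\label{dxi}
\pl_a\ph=Q_{aa},\qquad
\pl_aQ^{kl}_{ij}=\mathbf 1_{i=a}\,Q^{k+1,l}_{ij}+\mathbf 1_{j=a}\,Q^{k,l+1}_{ij}-Q^{k0}_{ia}\,Q^{0l}_{aj}.
\end{equation}
Suppose a variation of $K$ has the form $\dot K=[\cP,K]$, with $\cP$ a diagonal matrix of differential operators. From $\dot R=(I+R\chi)\dot K(I+\chi R)$ and $\dot\ph=-\Tr\,(I+R\chi)\dot K\chi$ we get
\begin{equation}\label{var}
\dot R=[\cP,R]-R\,[\cP,\chi]\,R,\qquad \dot\ph=-\Tr\,[\cP,R]\,\chi.
\end{equation}
Let $D=d/du$. By (\ref{lin}), $\nabla_j$ is such a variation, with $\cP$ equal to $-D^2$ on the $j$th component and zero on the others. So is $\pl_t$, with $\cP=-D^3/3$. The kernel of $[D^k,R]$ is $(\pl_u^k-(-\pl_v)^k)R$, which on the diagonal is a total derivative. Hence
\begin{equation}\label{first}
\nabla_j\ph=Q^{01}_{jj}-Q^{10}_{jj},\qquad \pl_t\ph=-\tfrac13\sum_iT_i,\qquad T_i=Q^{20}_{ii}-Q^{11}_{ii}+Q^{02}_{ii}.
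\end{equation}
The first formula of (\ref{var}) gives, when all lower indices are $jj$,
\begin{equation}\label{dtau}
\nabla_jQ^{kl}=-Q^{k+2,l}+Q^{k,l+2}+Q^{k0}Q^{1l}-Q^{k1}Q^{0l}.
\end{equation}

\step{3. Proof of Theorem 1.} We compute $\pl_jT_i$. First let $i=j$ and drop the lower indices. Repeated use of (\ref{dxi}), (\ref{first}) and (\ref{dtau}) gives
\begin{align*}
\pl_jT_j&=Q^{30}+Q^{03}+Q^{10}Q^{01}-Q\,(Q^{20}+Q^{02}),\\
\nabla_j^2\ph&=Q^{30}-Q^{21}-Q^{12}+Q^{03}+2QQ^{11}-(Q^{10})^2-(Q^{01})^2,\\
\pl_j^4\ph+6(\pl_j^2\ph)^2&=Q^{30}+3Q^{21}+3Q^{12}+Q^{03}-Q\,(4Q^{20}+6Q^{11}+4Q^{02})\\
&\qquad+3(Q^{10})^2+4Q^{10}Q^{01}+3(Q^{01})^2.
\end{align*}
Therefore
\begin{equation}\label{Tjj}
4\,\pl_jT_j=\pl_j^4\ph+6(\pl_j^2\ph)^2+3\nabla_j^2\ph.
\end{equation}

Now let $i\ne j$. Write $\alpha=Q_{ij}$, $\beta=Q_{ji}$, $\rho=Q_{ii}$, and let a prime denote $\pl_i$. By (\ref{dxi}),
\begin{align*}
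Q^{10}_{ij}&=\alpha'+\rho\alpha,&Q^{20}_{ij}&=(\alpha'+\rho\alpha)'+Q^{10}_{ii}\alpha,\\
Q^{01}_{ji}&=\beta'+\rho\beta,&Q^{02}_{ji}&=(\beta'+\rho\beta)'+Q^{01}_{ii}\beta,
\end{align*}
and $Q^{10}_{ii}+Q^{01}_{ii}=\rho'+\rho^2$. Also $\pl_jQ^{kl}_{ii}=-Q^{k0}_{ij}Q^{0l}_{ji}$. It follows that
\begin{equation}\label{ab}
\pl_i\pl_j\ph=-\alpha\beta,\qquad \nabla_i\pl_j\ph=\alpha'\beta-\alpha\beta',
\end{equation}
\begin{equation}\label{Tij}
\pl_jT_i=-(\alpha\beta)''-3\rho'\alpha\beta+3\alpha'\beta'
=\pl_i^3\pl_j\ph+3(\pl_i^2\ph)(\pl_i\pl_j\ph)+3\alpha'\beta'.
\end{equation}
Only $\alpha'\beta'$ remains to be expressed through $\ph$. By (\ref{ab}),
\[(\nabla_i\pl_j\ph)^2-(\pl_i^2\pl_j\ph)^2=-4\,\alpha\beta\,\alpha'\beta'=4\,(\pl_i\pl_j\ph)\,\alpha'\beta'.\]
So the quotient in (\ref{main}) is the smooth function $\alpha'\beta'$. Applying $\pl_j$ to the formula for $\pl_t\ph$ in (\ref{first}), and using (\ref{Tjj}) and (\ref{Tij}), we obtain (\ref{main}). By (\ref{ab}) the two quotients in (\ref{static}) are $-\pl_i\log|\alpha/\beta|$ and $\pl_j\log|\alpha/\beta|$, which proves (\ref{static}).

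Finally, suppose that for some $t$ the zeros of $\pl_i\pl_j\ph$ have an interior point. Then $\pl_i\pl_j\ph\equiv0$ for that $t$, by analyticity. Letting the other $\x_l$ tend to $\iy$, we find that $h(t,\cdot)$ is independent at any two distinct points. By continuity each $h(t,\tau)$ is independent of itself, hence constant. This contradicts $F_1>0$.

\step{4. The boundary conditions.} Write $a=m-1$, $b=m$ and $\dl=\tau_b-\tau_a=\ep^2$, and let $p_\dl$ also denote convolution with $p_\dl$. Delete one of the indices $b$, $a$. Let $K^\circ\chi$ be the operator on the remaining indices, and define
\[Y=K_{ba}+K_{b\,\cdot}\,\chi\,(I-K^\circ\chi)^{-1}K_{\cdot\,a},\]
where the dot runs over the remaining indices. We write $Y^+$ if $b$ is deleted and $Y^-$ if $a$ is deleted.

The singular entry $K_{ab}$ occurs in neither. So (\ref{bd}) shows that $Y^\pm(u,v)$ is analytic in $\dl$ near $0$ and in the other $\tau_j,\x_j$, and entire in $u,v$, with
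\begin{equation}\label{Ybd}
|Y^\pm(u,v)|\le C\,e^{C(|u|^2+|v|^2)}.
\end{equation}
The bound is locally uniform in the parameters and holds also for derivatives. At $\dl=0$, $Y^+$ is the $a,a$ entry of the resolvent for $m-1$ points, so $Y^+(\x_a,\x_a)=c$ there.

Since $S_x*p_\dl=S_{x+\dl}$, for small $\dl>0$ and all $j$ we have
\[K_{jb}=(K_{ja}-\mathbf 1_{j=a}I)\,p_\dl,\qquad K_{aj}=p_\dl\,(K_{bj}-\mathbf 1_{j=b}I).\]
Insert these in the Schur complements $K_{bb}+K_{b\,\cdot}\,\chi(I-K^\circ\chi)^{-1}K_{\cdot\,b}$ and $K_{aa}+K_{a\,\cdot}\,\chi(I-K^\circ\chi)^{-1}K_{\cdot\,a}$. They become $Y^+(1-\chi_a)\,p_\dl$ and $p_\dl\,(1-\chi_b)Y^-$ respectively. Hence
\begin{equation}\label{schur}
\begin{aligned}
e^{\ph-\ph^+}&=\det\big(I-Y^+(1-\chi_a)\,p_\dl\,\chi_b\big),\\
e^{\ph-\ph^-}&=\det\big(I-p_\dl\,(1-\chi_b)\,Y^-\chi_a\big).
\end{aligned}
\end{equation}
After rescaling, the first is the Fredholm determinant on $(z,\iy)$ of the kernel
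\[M(u,v)=\ep\int_{-\iy}^0Y^+(\x_a+\ep u,\,\x_a+\ep y)\,p_1(y-v)\,dy.\]
For $z$ bounded below and $\ep$ in a small complex disc, (\ref{Ybd}) gives $|M(u,v)|\le C|\ep|\,e^{u^2/10-v^2/5}$. By Hadamard's inequality the determinant is analytic in $\ep$ in this disc and smooth in the other variables, and it is $1+O(e^{-z^2/10})$ as $z\to+\iy$. Its term of first order in $\ep$ is
\[-\ep\,c\int_z^\iy\!\int_{-\iy}^0p_1(y-u)\,dy\,du=\ep\,c\,g(z).\]
Together with Theorem 1, this proves (i) and the first half of (ii).

The second determinant in (\ref{schur}), rescaled about $\x_b$, has the transposed form on $(-z,\iy)$. The point $(\tau_b,\x_b)$ now moves with $\ep$, but it stays in a fixed small complex neighborhood of $(\tau_a,\x_a)$ if $|\ep|\le\ep_0/(1+|z|)$. Cauchy's estimate on this disc shows that the $k$th Taylor coefficient of $\ph-\ph^-$ is $O(|z|^ke^{-z^2/10})$ as $z\to-\iy$. This completes (ii).

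Each Taylor coefficient of $\ph-\ph^+$ is a polynomial, without constant term, in derivatives of $Y^+$ at $\dl=0$, $u=v=\x_a$. The coefficients of the polynomial depend only on $z$. These derivatives tend to zero as $\x_a\to+\iy$. Indeed, for $u$ and $v$ within distance $1$ of $\x_a$, the row $K_{b\,\cdot}$ is $O(e^{-N\x_a})$ for every $N$ by (\ref{bd}), while the conjugated column $K_{\cdot\,a}$ is $O(e^{m\x_a})$. The inverse of $I-K^\circ\chi$ stays bounded, because this operator converges in norm to an invertible one. This proves (iii).

\step{5. Uniqueness.} Put $w=\x_b-\x_a=\ep z$, and in this part write $\x=\x_a$, $\tau=\tau_a$ and $p=p_\dl(w)$. In the variables $\x,\tau,w,\dl$,
\[\pl_b=\pl_w,\qquad \pl_a=\pl_\x-\pl_w,\qquad \nabla_b=\pl_\dl,\qquad \nabla_a=\pl_\tau-\pl_\dl.\]
Here $O(\ep^l)$ will mean $\ep^l$ times a function that is smooth for $\ep\ge0$. Since $\pl_w=\ep^{-1}\pl_z$ and $\pl_\dl=(2\ep^2)^{-1}(\ep\pl_\ep-z\pl_z)$, we give $\pl_w$ weight $1$, $\pl_\dl$ weight $2$, and the other derivatives weight $0$. By (i),
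\[\ph=\ph^++c\,G+O(\ep^2),\qquad G=\ep\,g(z),\qquad G_\dl=G_{ww}=-p.\]
So a derivative of $\ph$ of weight $l\ge1$ is $O(\ep^{1-l})$, and one of weight $0$ is $O(1)$.

Let $\cE_j$ be the left side of (\ref{main}). The denominators in $\cE_a$ and $\cE_b$ are
\[\pl_a\pl_b\ph=c\,p+O(1),\quad \pl_i\pl_b\ph=g'\,\pl_ic+O(\ep),\quad \pl_i\pl_a\ph=(1-g')\,\pl_ic+O(\ep),\]
where $i<a$, and $0<g'<1$. We work on the set where $c$ and all the $\pl_ic$ are nonzero. It is open and dense by Theorem 1, and on it the denominators have exactly the orders shown. Expanding, we find
\begin{align}
4\,\cE_b&=\ph_{\dl\dl}-\ph_{wwww}-\frac{\ph_{\dl w}^2-\ph_{www}^2}{\ph_{ww}}+\cdots,\label{E1}\\
\cE_b-\cE_a&=\ph_{\x www}-\frac{\ph_{\x\dl}\,\ph_{\dl w}+\ph_{\x ww}\,\ph_{www}}{2\,\ph_{ww}}+\cdots.\label{E2}
\end{align}
By the count of weights, the omitted terms are $O(\ep^{-2})$ in (\ref{E1}) and $O(\ep^{-1})$ in (\ref{E2}). In particular the terms with $i<a$ are $O(1)$, and the quadratic terms in (\ref{E2}) combine to
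\[(\ph_{\x\x}-2\ph_{\x w})\big(\pl_a\pl_b\ph-\tfrac12\pl_a^2\ph-\tfrac12\pl_b^2\ph\big).\]

Suppose $\tl\ph$ is another function as in Theorem 2. By analyticity in $\ep$, it suffices to show that $\tl\ph$ and $\ph$ have the same Taylor coefficients at $\ep=0$. If they do not, then
\[\tl\ph-\ph=u+O(\ep^{k+1}),\qquad u=\ep^kU,\]
where $k\ge2$ by (i), and $U$ is independent of $\ep$ and not identically zero. By (ii), $U$ decreases rapidly as $z\to\pm\iy$. Replacing $\ph$ by $\tl\ph$ changes each derivative by at most $\ep^{k-1}$ times its order in the count above. So a term counted as $O(\ep^{-l})$ changes by $O(\ep^{k-1-l})$. It follows that $u$ solves the linearizations at $cG$ of the displayed parts of (\ref{E1}) and (\ref{E2}).

The first linearization, written for $y=u_\dl-u_{ww}$, is
\[y_\dl+y_{ww}+\frac w\dl\,y_w=0.\]
In terms of $L=\pl_z^2+\tfrac12z\,\pl_z$ this says
\[\big(L+\tfrac{k-2}2\big)\big(L-\tfrac k2\big)\,U=0.\]
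The Fourier transform of $U$ in $z$ is smooth. Write it as $e^{-\zeta^2}V(\zeta)$. Then $L$ acts on $V$ as $-\frac12(\zeta\pl_\zeta+1)$, so on each half-line $V$ is a linear combination of $\zeta^{k-3}$ and $\zeta^{-k-1}$. Smoothness at $0$ forces $V=0$ if $k=2$. If $k\ge3$ it forces $V$ to be a multiple of $\zeta^{k-3}$, that is,
\begin{equation}\label{u}
u=\lambda\,\dl^{k-1}\,\pl_w^{k-3}p,
\end{equation}
with $\lambda$ independent of $\dl$ and $w$.

The second linearization is
\[\pl_\x\Big\{u_{www}-\frac{p_w}{2p}\,(u_\dl+u_{ww})\Big\}
=\frac{c_\x}{c}\Big\{\tfrac12(u_\dl+u_{ww})_w-\frac{p_w}p\,u_{ww}\Big\}.\]
For $u$ as in (\ref{u}), the equations $p_\dl=p_{ww}$ and $2\dl\,p_w=-wp$ (the subscripts here being derivatives) give
\[\tfrac12(u_\dl+u_{ww})=u_{ww}+\frac{k-1}{2\dl}\,u,\qquad
u_{www}-\frac{p_w}p\,u_{ww}=-\frac{k-1}{2\dl}\,u_w.\]
So the right side vanishes, and the left side is $-\frac{k-1}{2\dl\,p}\,\pl_\x\pl_w(pu)$. Therefore $\pl_\x\lambda=0$.

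This holds on a dense set, so by continuity $U$ is everywhere independent of $\x$. By (iii), $U\to0$ as $\x\to+\iy$. Hence $U\equiv0$, a contradiction, and Theorem 2 is proved.

\step{6. Proof of Theorem 3.} When $h_0=-\iy$ outside an interval $[-\ell,\ell]$, the kernel takes the form \cite[\S4.1]{MQR}, \cite[\S1.1]{QR}
\[W(x,u;x',v)=\iint S_{-\ell-x}(y-u)\,H(y,y')\,S_{x'-\ell}(y'-v)\,dy\,dy'.\]
Here $H$ is the transition density of $B$ from time $-\ell$ to time $\ell$, restricted to paths that meet the hypograph of $h_0$. Expand $H$ by inclusion-exclusion over the wedges, change the sign of the integration variables, and use $S_x(-s)=A_x(s)$. This identifies $I-K\chi$ as a Schur complement, and gives $F_m=\det(I-\mathcal K\chi)$ on the $m+n$ half-lines $(\x_j,\iy)$ and $(\eta_k,\iy)$, where
\[\mathcal K(u,v)=\begin{pmatrix}
-\mathbf 1_{i<j}\,p_{\tau_j-\tau_i}(u-v)&A_{\sigma_l-\tau_i}(u+v)\\[2pt]
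A_{\tau_j-\sigma_k}(u+v)&-\mathbf 1_{k<l}\,p_{\sigma_l-\sigma_k}(u-v)\end{pmatrix}.\]
The rows are indexed by $i,k$ and the columns by $j,l$. The eliminated block has determinant $1$.

This kernel has the decay of Part 1 after the same conjugation, so (\ref{dxi}) and (\ref{var}) apply to it. Replace each $\x_j$ by $\x_j+s$, and write its matrices $Q^{kl}$ as
\[Q^{kl}=\begin{pmatrix}r^{kl}&q^{kl}\\ \tl q^{kl}&\tl r^{kl}\end{pmatrix},\]
omitting the superscript $00$. Adding $s$ to the $\eta_k$ instead has the same effect, by a change of variables. So (\ref{dxi}) computes the derivative in $s$ in two ways, and gives (\ref{o3}) together with
\begin{equation}\label{rel}
q'=q^{10}-rq=q^{01}-q\tl r,\qquad (q^{10})'=q^{20}-r^{10}q,\qquad r'=r^{10}+r^{01}-r^2.
\end{equation}

Let $\cP$ be $D^2+2\tau_jD-u$ on the first $m$ components and $u-2\sigma_kD$ on the last $n$. It commutes with $\mathcal K$, because $A_x''-2xA_x'=sA_x$ and $2\dl\,p_\dl'(w)=-w\,p_\dl(w)$. By (\ref{var}), $[\cP,R]=R\,[\cP,\chi]\,R$. The upper right block of this identity, evaluated at the endpoints, is
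\[q^{20}+2\tau q^{10}-(s+\x)q-q\eta-2q^{01}\sigma=rq^{10}-r^{01}q+2r\tau q-2q\sigma\tl r.\]
By (\ref{rel}), $q^{20}-rq^{10}+r^{01}q=q''+2r'q$. Eliminating the remaining $q^{10}$ and $q^{01}$ by (\ref{rel}) gives (\ref{o1}). Equation (\ref{o2}) follows on interchanging the two groups of indices, which preserves the form of $\mathcal K$. The solution exists for all $s$ because $F_m>0$.

To verify (\ref{bc}), translate the half-lines so that they do not depend on $s$. Then $\mathcal K=-\Gamma+\mathcal A$, where the Gaussian part $\Gamma$ is nilpotent and independent of $s$, and the Airy part $\mathcal A$ is $O(e^{-2s^{3/2}/3+Cs})$. Thus
\[R=-\Gamma(I+\chi\Gamma)^{-1}+(I+\Gamma\chi)^{-1}\mathcal A\,(I+\chi\Gamma)^{-1}+O(e^{-4s^{3/2}/3+Cs}).\]
The first term is block diagonal, and by inclusion-exclusion its values at the endpoints are $-P$ and $-\tl P$. The second contributes $A_{\sigma_k-\tau_j}(s+\x_j+\eta_k)$ to $q_{jk}$, plus Gaussian integrals of functions $A_x$ with $x<\sigma_k-\tau_j$, taken at arguments at least $s-C$. These integrals are negligible, since $A_x$ is eventually decreasing and
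\[A_x(s+O(1))=\exp\big\{-\tfrac23s^{3/2}+xs+O(\sqrt s)\big\}.\]
The same argument applies to $\tl q$, so (\ref{bc}) holds. Since $(\log F_m)'=\Tr r$ and $\Tr P=0$, the formula for $F_m$ follows from (\ref{o3}) by integrating twice.

It remains to prove uniqueness. Consider first the scalar equation
\begin{equation}\label{sc}
y''-2xy'-(s+\kappa)\,y=f,\qquad |f(s)|\le\mu\,e^{-s^{3/2}}\quad(s\ge s_0),
\end{equation}
with $s_0$ large. Variation of parameters gives a solution $\int_s^\iy J(s,s_1)f(s_1)\,ds_1$. By the asymptotics of $\Ai$ and ${\rm Bi}$, $|J(s,s_1)|\le C\exp\{\frac56(s_1^{3/2}-s^{3/2})\}$. So this solution satisfies
\begin{equation}\label{volt}
|y(s)|\le C\,s_0^{-1/2}\mu\,e^{-s^{3/2}}\qquad(s\ge s_0).
\end{equation}
It is the only solution that is $o(A_x(s+\kappa))$, because no nonzero solution of the homogeneous equation has that property.

For any solution of (\ref{o1})--(\ref{bc}), $q$ and $\tl q$ are $O(e^{-2s^{3/2}/3+Cs})$. By (\ref{o3}), $r+P$ and $\tl r+\tl P$ are then $O(e^{-4s^{3/2}/3+Cs})$. Let $\Delta$ and $\tl\Delta$ be the differences of the $q$ and of the $\tl q$ for two solutions. Then $\Delta_{jk}$ satisfies the equation in (\ref{sc}), with $x=\sigma_k-\tau_j$, $\kappa=\x_j+\eta_k$, and $f$ the $j,k$ entry of
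\[2[\tau,P]\,\Delta+2\Delta\,[\sigma,\tl P]+O(e^{-s^{3/2}}).\]
By (\ref{bc}), $\Delta_{jk}=o(A_x(s+\kappa))$. As $P$ and $\tl P$ are strictly upper triangular, the linear terms in $f$ involve only $\Delta_{j'k}$ with $j'>j$ and $\Delta_{jk'}$ with $k'<k$. Induction on $k-j$ and (\ref{volt}) show that $\Delta=O(e^{-s^{3/2}})$. The same holds for $\tl\Delta$. Hence
\[\nu=\sup_{s\ge s_0}e^{s^{3/2}}\big(|\Delta|+|\tl\Delta|\big)\]
is finite. By (\ref{o3}) the differences of the $r$ and of the $\tl r$ are at most $C\nu\,e^{-s^{3/2}}$ for $s\ge s_0$. Every $f$ therefore has such a bound, with $C$ independent of $s_0$. Now (\ref{volt}) gives $\nu\le Cs_0^{-1/2}\nu$, so $\nu=0$ when $s_0$ is large. The two solutions agree on a half-line, and hence everywhere.

\end{document}
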